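\documentclass{amsart}
\usepackage{amsthm,amsmath,amsfonts,amssymb,enumerate}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathcal N}
\newcommand{\angled}[1]{\langle#1\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\title{Euclidean Artin groups that are not Helly}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
\noindent We prove that the Artin groups of types $\widetilde E_6$, $\widetilde E_7$ and $\widetilde E_8$ do not act geometrically on injective metric spaces, and neither do their products with free abelian groups. In particular, not every Artin group is Helly.
\end{abstract}

\maketitle

\section{Introduction}

A metric space is \emph{injective} if closed balls $B(p_i,r_i)$ have a common point whenever $r_i+r_j\geq d(p_i,p_j)$ for all $i,j$. A connected graph is \emph{Helly} if every family of pairwise intersecting combinatorial balls has a common vertex. By a \emph{geometric} action we mean a proper and cocompact action by isometries on a proper metric space. A group is \emph{injective}, or \emph{Helly}, if it acts geometrically on an injective space, or on a Helly graph. Cocompactly cubulated groups are Helly, and Helly groups are injective and biautomatic \cite{CCGHO}.

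The \emph{Artin group} of a simply laced Dynkin diagram has a generator $T_i$ for each node $i$. The relations are $T_iT_jT_i=T_jT_iT_j$ for adjacent nodes and $T_iT_j=T_jT_i$ for the other pairs. General Artin groups allow longer braid relations, as well as pairs with no relation.

Few Artin groups are cocompactly cubulated \cite{HJP,HaeCub}, but many are Helly. Huang and Osajda proved this for all Artin groups of FC type, including the spherical ones, and for weak Garside groups of finite type \cite{HO}. The question whether Artin groups are Helly in general is raised in \cite[\S9]{CCGHO}. To our knowledge no Artin group was known not to be Helly, or not to be injective. We show that there are such groups among the Euclidean ones.

\begin{thm}\label{thm:main}
For $n=6,7,8$, the Artin group of type $\widetilde E_n$ is not injective. In particular, it is not Helly.
\end{thm}

By a theorem of Paolini and Salvetti \cite{PS}, this group has a finite classifying space of dimension $n$. So Theorem~\ref{thm:main} is a special case of the following.

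\begin{thm}\label{thm:general}
Let $A$ be the Artin group of type $\widetilde E_n$, where $n=6,7,8$, and let $k\geq 0$. Suppose that a group $G$ contains $A\times\Z^k$ and has a finite classifying space of dimension $n+k$. Then $G$ is not injective.
\end{thm}

\subsection{Remarks}

Theorem~\ref{thm:general} applies to the product of $A$ with any right-angled or spherical Artin group. Together with \cite{HO}, it shows that $A\times\Z^k$ is never a weak Garside group of finite type. In contrast, Haettel and Huang proved that for many non-spherical Artin groups, including those of type $\widetilde A_n$, the product with $\Z$ is a Garside group \cite{HH}.

We do not decide whether $A$ has a finite index subgroup that is Helly, since the proof compares translation lengths of conjugate elements. We also use local compactness of the injective space. Hence we say nothing about cobounded actions on injective spaces that are not proper, which exist for all hierarchically hyperbolic groups \cite{HHP}.

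\subsection{Some historical background}

The study of group actions on injective spaces owes much to Lang \cite{Lang}, and a flat torus theorem for spaces with convex bicombings was proved by Descombes and Lang \cite{DL}. Hoda characterised the crystallographic groups that are Helly \cite{Hoda}. His obstruction lies in the point group. It rules out the Coxeter groups of type $\widetilde E_n$, although they are virtually Helly. Azuelos and Hagen obtained related restrictions for hierarchically hyperbolic groups \cite{AH}.

Injective metrics on complexes associated with Artin groups have been used to prove cases of the $K(\pi,1)$ conjecture \cite{HaeLat,HoHu}, but the actions on these complexes are not proper. On the negative side, a recent preprint \cite{OAI} gives an Artin group on $116$ generators that is not CAT(0). This does not answer the question above, since injective spaces need not be CAT(0).

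Our strategy comes from the work of Huang, Jankiewicz and Przytycki on $2$-dimensional Artin groups \cite{HJP}. They show that in a cocompactly cubulated group a product subgroup of top rank has a convex core that splits as a product. Intersections of such subgroups must then follow the factors, while translation along a factor defines a homomorphism. These two facts contradict a relation in the Artin group. Similar rigidity of flats in cube complexes and coarse median spaces appears in \cite{WW,HaeCub,MP}. Here we find its counterpart for injective spaces.

\subsection{Proof outline}

Let $G$ be an injective group. On an abelian subgroup of top rank, translation length is a norm of the form $\max_i|x_i|$. We prove in Theorem~\ref{thm:flat} that the coordinates $x_i$ are constrained in two ways. If $x_i$ strictly dominates the other coordinates at an element $z$, then $x_i$ extends to a homomorphism on the centraliser of $z$. Moreover, the flat can branch only along hyperplanes $x_i=0$ and $x_i=\pm x_j$.

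A Euclidean Artin group contains a lift of the translation lattice of its Coxeter group, and this lattice branches along the kernel of each simple root. So each simple root involves at most two coordinates. The Bernstein relation then implies that the other coordinates vanish on the corresponding coroot, up to a correction coming from $\Z^k$. The usual coordinates for the root systems $A_n$ and $D_n$ have these properties, but no coordinates for $E_n$ do.

\subsection{Organization}

Section~\ref{sec:prelim} contains background on injective spaces. In Section~\ref{sec:flats} we prove Theorem~\ref{thm:flat}. In Section~\ref{sec:artin} we describe the abelian subgroups of Artin groups that we need, and prove a lemma on the diagrams $E_n$. Theorem~\ref{thm:general} is proved in Section~\ref{sec:main}.

\section{Preliminaries}\label{sec:prelim}

Throughout this section and the next, $G$ is a group acting geometrically on an injective space $X$. We use the standard fact that a $1$-Lipschitz map to $X$ from a subset of a metric space has a $1$-Lipschitz extension to the whole space \cite{Lang}.

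\subsection{Translation length}

The \emph{translation length} of $g\in G$ is $|g|=\lim_m \frac1m d(p,g^mp)$. It is independent of $p\in X$, invariant under conjugation, and at most $d(p,gp)$. A point $o$ is \emph{minimal} for a subgroup $H$ if $d(o,ao)=|a|$ for all $a\in H$.

The next lemma is a form of the flat torus theorem. We include the averaging argument, which follows \cite{DL}, because we make no assumption on the dimension of $X$.

\begin{lem}\label{lem:minimal}
Every finitely generated free abelian subgroup $H\leq G$ has a minimal point. Translation length extends to a norm on $V_H=H\otimes\R$.
\end{lem}

\begin{proof}
Consider the convex set of functions $f\colon X\to\R$ with $f(p)+f(q)\geq d(p,q)$ for all $p,q$. By \cite[Propositions~3.1 and~3.7]{Lang}, there is a map $\pi$ from this set to $X$ that is $1$-Lipschitz for the supremum distance and equivariant under isometries of $X$.

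Fix $p\in X$ and a basis of $H$. Let $\Phi_m\subset H$ be the box of radius $m$, let $f_m$ be the average of the functions $d(bp,\cdot)$ over $b\in\Phi_m$, and let $o_m=\pi(f_m)$. Given $a\neq 1$ in $H$, split $\Phi_m$ into maximal progressions $b,ab,\ldots,a^{l-1}b$. The difference between $f_m$ and its translate by $a$ telescopes along each progression, which thus contributes at most $d(p,a^lp)/|\Phi_m|$. The number of progressions is $o(|\Phi_m|)$, so $\limsup_m d(o_m,ao_m)\leq|a|$.

After passing to a subsequence, we can choose $g_m\in G$ so that $g_mo_m$ converges to a point $o'$. By properness we can also assume that $g_mag_m^{-1}$ is independent of $m$ for each $a$ in the basis, and hence for each $a\in H$. Then $o=g_m^{-1}o'$ is minimal for $H$.

It follows that translation length is subadditive on $H$. It is also homogeneous, so it extends to a seminorm on $V_H$. This is a norm, since by properness only finitely many $a\in H$ have $|a|\leq 1$.
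\end{proof}

We denote this norm by $|\cdot|$ as well, and use additive notation in $V_H$.

\subsection{Cubes and rank}

A \emph{system of $M$ pairs} is a family of points $p_1^\pm,\ldots,p_M^\pm$ of $X$, each with a real weight $w(p)$. We call $p_i^+$ and $p_i^-$ \emph{partners}. The \emph{slack} between two members is
\[\sigma(p,q)=w(p)+w(q)-d(p,q).\]
The \emph{gap} of the system is the least slack between members that are not partners, where we allow $p=q$. The following construction of cubes goes back to Dress \cite{Dress}.

\begin{lem}\label{lem:cube}
Suppose that in a system of $M$ pairs all partners have slack $0$, and the gap is at least $2R\geq0$. Then $X$ contains an isometric copy of $[-R,R]^M$ with the $\ell^\infty$ metric.
\end{lem}

\begin{proof}
Let $P$ be the family of points. For $y\in[-R,R]^M$ define $f_y\in\ell^\infty(P)$ by $f_y(p_i^\pm)=w(p_i^\pm)\mp y_i$. Then $f_y(p)+f_y(q)\geq d(p,q)$ for all $p,q$, with equality for partners. If $q'$ is the partner of $q$, then
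\[f_y(q)-d(p,q)=d(q,q')-f_y(q')-d(p,q)\leq d(p,q')-f_y(q')\leq f_y(p).\]
Hence $f_y$ is at distance at most $f_y(p)$ from the function $d(p,\cdot)$.

The assignment $d(p,\cdot)\mapsto p$ preserves distances, so it extends to a $1$-Lipschitz map $\phi\colon\ell^\infty(P)\to X$. We have $d(\phi(f_y),p)\leq f_y(p)$, and applying this to two partners shows that equality holds. Thus $y\mapsto\phi(f_y)$ is $1$-Lipschitz and $d(\phi(f_y),p_i^-)=w(p_i^-)+y_i$ for each $i$. So this map is an isometric embedding.
\end{proof}

\begin{cor}\label{cor:gap}
Suppose that $G$ has a finite classifying space of dimension $N$. Then there is a constant $K$ with the following property. In every sequence of systems of $N+1$ pairs in which the slacks between partners tend to $0$, the upper limit of the gaps is at most $K$.
\end{cor}

\begin{proof}
Changing the weights by amounts that tend to $0$, we can make the slacks between partners vanish. So if there were no such $K$, then by Lemma~\ref{lem:cube} the space $X$ would contain arbitrarily large cubes of dimension $N+1$. By cocompactness and the Arzel\`a--Ascoli theorem it would contain $(\R^{N+1},\ell^\infty)$. But $\R^{N+1}$ does not embed quasi-isometrically in a group acting geometrically on a contractible $N$-dimensional cell complex. This is what the proof of \cite[Lemma~2.5]{HJP} shows, without using the CAT(0) hypothesis of that lemma.
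\end{proof}

\subsection{Elementary forms}

An \emph{$\ell^\infty$-space} is a normed space $V$ whose norm is $\max_i|x_i|$ for some basis $x_1,\ldots,x_N$ of $V^*$. We call the $x_i$ the \emph{coordinates}. The forms $\pm x_i$ are the extreme points of the dual unit ball, so the coordinates are determined by the norm up to sign and order. An \emph{axis} is a line on which all coordinates but one vanish. We say that $x_i$ \emph{dominates} at $v$ if $x_i(v)>0$ and $x_i(v)>|x_j(v)|$ for all $j\neq i$. The norm is differentiable at $v\neq 0$ exactly when some $x_i$ dominates at $v$ or at $-v$.

A linear form is \emph{elementary} if it is a nonzero multiple of $x_i$, or of $x_i\pm x_j$ with $i\neq j$. Its \emph{support} is $\{i\}$ or $\{i,j\}$, respectively. A subspace is \emph{elementary} if it is an intersection of kernels of elementary forms.

\begin{lem}\label{lem:elementary}
An elementary subspace $U\subseteq V$ is an $\ell^\infty$-space. Up to sign, its coordinates are the nonzero restrictions of the coordinates of $V$.
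\end{lem}

\begin{proof}
The equations of $U$ force some coordinates to vanish and divide the others into classes that agree up to sign. One representative from each class can be prescribed freely.
\end{proof}

\section{Flats of top rank}\label{sec:flats}

Let $H\leq G$ be free abelian of rank $N$. A nonzero linear form on $V_H$ is \emph{branching} if its kernel is spanned by a subgroup $C\leq H$ that is centralised by an element of $G$ with no nontrivial power in $H$.

\begin{thm}\label{thm:flat}
Let $G$ be a group with a finite classifying space of dimension $N$, acting geometrically on an injective space $X$. Let $H\leq G$ be free abelian of rank $N$. Then the following hold.
\begin{enumerate}
\item $V_H$ is an $\ell^\infty$-space.
\item If a coordinate $x_i$ dominates at $z\in H$, then $x_i$ extends to a homomorphism $\chi$ from the centraliser of $z$ in $G$ to $\R$. Moreover, for every finitely generated free abelian subgroup $H'\leq G$ containing $z$, the norm of $V_{H'}$ is differentiable at $z$ with derivative $\chi$.
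\item Every branching form on $V_H$ is elementary.
\end{enumerate}
\end{thm}

Part (1) is in the spirit of \cite{DL,Hoda}. Part (2) is an analogue of the splitting of centralisers in CAT(0) groups \cite[Theorem~II.6.12]{BH}. Part (3) may be compared with the results of Miesch on gluing injective spaces \cite{Miesch}.

For the rest of this section we fix a minimal point $o$ for $H$ and the constant $K$ from Corollary~\ref{cor:gap}.

\subsection{Coordinates}

Suppose that $z_1,\ldots,z_M\in H$ are nontrivial and satisfy
\begin{equation}\label{eq:strict}
|z_i\pm z_j|<|z_i|+|z_j|\quad\text{for } i\neq j.
\end{equation}
The $i$-th \emph{standard pair} at level $m$ consists of the points $z_i^{m}o$ and $z_i^{-m}o$, both with weight $m|z_i|$. These partners have slack $0$. By \eqref{eq:strict}, all other slacks among standard pairs grow linearly in $m$.

\begin{proof}[Proof of Theorem~\ref{thm:flat}(1)]
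Suppose that the norm is differentiable at $v_1,\ldots,v_{N+1}$, and that no two of the derivatives agree up to sign. Then the $v_i$ satisfy \eqref{eq:strict}. Indeed, if equality held, a supporting functional of the norm at $v_i\pm v_j$ would be supporting at both $v_i$ and $\pm v_j$. After perturbing and rescaling we can assume that the $v_i$ lie in $H$. Their standard pairs contradict Corollary~\ref{cor:gap}.

So the norm has at most $N$ derivatives up to sign. Its points of differentiability are dense, so it is the maximum of the absolute values of these forms. Since it is a norm, they form a basis of $V_H^*$.
\end{proof}

From now on $z_i$ denotes an element of $H$ at which $x_i$ dominates. Any such elements $z_1,\ldots,z_N$ satisfy \eqref{eq:strict}.

\subsection{Centralisers}

Suppose that $x_1$ dominates at $z\in H$, and let $X_z$ be the set of $p\in X$ with $d(p,zp)=|z|$. It contains $Ho$ and is invariant under the centraliser of $z$. For $p\in X_z$ and $m\geq0$ we have $d(p,z^mp)=m|z|$. Hence for $p,q\in X_z$ the sequence $d(p,z^mq)-m|z|$ is nonincreasing and bounded below. Set
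\[\delta(p,q)=\lim_{m\to\infty}\big(d(p,z^mq)-m|z|\big),\qquad \rho(p,q)=\delta(p,q)+\delta(q,p).\]
The function $\delta$ vanishes on the diagonal, satisfies the triangle inequality, and is invariant under the centraliser of $z$. So $\rho$ is an invariant pseudometric. We have $\delta(p,zq)=\delta(p,q)+|z|$ and $\rho(q,zq)=0$. Since $x_1$ dominates at $z$, we also have $\delta(o,ao)=x_1(a)=-\delta(ao,o)$ for $a\in H$.

\begin{lem}\label{lem:bounded}
For every $q\in X_z$ we have $\rho(o,q)\leq 2K$.
\end{lem}

\begin{proof}
Write $\rho=\rho(o,q)$ and $L=m|z|$. Consider the following two pairs, with the indicated weights:
\begin{align*}
&w(z^mq)=L+\delta(o,q)-\rho/4, && w(z^{-m}o)=L+\rho/4,\\
&w(z^{-m}q)=L+\delta(q,o)-\rho/4, && w(z^{m}o)=L+\rho/4.
\end{align*}
In each row the slack between the partners tends to $0$ as $m\to\infty$. The slack between $z^mo$ and $z^{-m}o$ is $\rho/2$, and so is the slack between $z^mq$ and $z^{-m}q$. The other slacks among these four points tend to infinity.

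Add the standard pairs of $z_2,\ldots,z_N$ at a fixed level $M$. For $a\in H$ we have $\delta(ao,q)\leq\delta(o,q)+|x_1(a)|$ and $\delta(q,ao)\leq\delta(q,o)+|x_1(a)|$. Therefore, as $m\to\infty$, the slack between $z_i^{\pm M}o$ and any of the four points above has limit at least
\[M\big(|z_i|-|x_1(z_i)|\big)-\rho/4.\]
For $M$ large, this exceeds $\rho/2$, and so do the slacks between non-partners in the standard pairs. We obtain a sequence of systems of $N+1$ pairs whose gaps tend to $\rho/2$. By Corollary~\ref{cor:gap}, $\rho/2\leq K$.
\end{proof}

\begin{lem}\label{lem:compact}
The pseudometric space $(X_z,\rho)$ is totally bounded.
\end{lem}

\begin{proof}
Let $D=2K+|z|+1$ and $q\in X_z$. Replacing $q$ by a translate under a power of $z$, which is at $\rho$-distance $0$, we can assume $0\leq\delta(o,q)\leq|z|$. Then $\delta(q,o)\leq 2K$ by Lemma~\ref{lem:bounded}. So for $m$ large, the points $z^{m}q$ and $z^{-m}q$ are within $m|z|+D$ of $o$. By injectivity the balls
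\[B(z^mq,m|z|),\qquad B(z^{-m}q,m|z|),\qquad B(o,D)\]
have a common point $q'$.

Apply this to two points $q_1,q_2$, with exponents $m_1,m_2$. Then
\[\delta(q_1,q_2)\leq d(z^{-m_1}q_1,z^{m_2}q_2)-(m_1+m_2)|z|\leq d(q_1',q_2').\]
Thus $\rho(q_1,q_2)\leq 2d(q_1',q_2')$. The lemma follows since $B(o,D)$ is compact.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flat}(2)]
We can assume $i=1$. Let $\Omega$ be the completion of the metric space associated with $(X_z,\rho)$. It is compact by Lemma~\ref{lem:compact}. The centraliser of $z$ acts on $\Omega$ by isometries, and hence preserves a probability measure $\mu$. For $p,p'\in X_z$, the function $q\mapsto\delta(p,q)-\delta(p',q)$ is $1$-Lipschitz for $\rho$, so we can define
\[\beta(p,p')=\int_\Omega\big(\delta(p,q)-\delta(p',q)\big)\,d\mu(q).\]
The function $\beta$ is invariant, and $\beta(p,p')+\beta(p',p'')=\beta(p,p'')$. Hence $\chi(g)=\beta(p,gp)$ does not depend on $p\in X_z$ and is a homomorphism. By the triangle inequality, $-\delta(p',p)\leq\beta(p,p')\leq\delta(p,p')$. Together with Lemma~\ref{lem:bounded}, this gives
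\[|\chi(g)-\delta(p,gp)|\leq 4K.\]

Now let $p$ be a minimal point for $H'$. For $a\in H'$, the number $\delta(p,ap)=\lim_m(|mz+a|-m|z|)$ is the one-sided derivative of the norm at $z$ in the direction $a$. It is positively homogeneous in $a$ and within $4K$ of $\chi(a)$, so it equals $\chi(a)$. Thus the norm of $V_{H'}$ is differentiable at $z$ with derivative $\chi$. For $H'=H$ this says that $\chi$ extends $x_1$.
\end{proof}

\subsection{Branching}

\begin{proof}[Proof of Theorem~\ref{thm:flat}(3)]
Let $\sum_i c_ix_i$ be a branching form. Its kernel is spanned by a subgroup $C\leq H$, centralised by an element $g$ with no nontrivial power in $H$. Call an index $i$ \emph{good} if $x_i$ dominates at some vector of the kernel, and \emph{bad} otherwise. Then $i$ is bad exactly when $|c_i|\geq\sum_{j\neq i}|c_j|$. If there are two bad indices $i,j$, then $|c_i|=|c_j|$ and the other coefficients vanish, so the form is elementary. Assume therefore that at most one index is bad. For each good $i$, choose $z_i$ in $C$.

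For $p\in X$ and every index $i$, set
\[h_i^\pm(p)=\lim_{m\to\infty}\big(d(p,z_i^{\pm m}o)-m|z_i|\big).\]
These functions are $1$-Lipschitz, and $h_i^++h_i^-\geq 0$. For $a\in H$ we have
\begin{equation}\label{eq:equivariant}
h_i^\pm(ap)=h_i^\pm(p)\mp x_i(a).
\end{equation}
Indeed, for $m'$ large we have $|\pm m'z_i-a|=m'|z_i|\mp x_i(a)$, and so
\[d(ap,z_i^{\pm(m+m')}o)\leq d(p,z_i^{\pm m}o)+m'|z_i|\mp x_i(a).\]
This gives one inequality in \eqref{eq:equivariant}, and replacing $a$ by $a^{-1}$ gives the other.

By \eqref{eq:equivariant}, we can choose $a_l\in H$ so that the points $q_l=a_lg^lo$, where $l\geq1$, have $h_i^+(q_l)-h_i^-(q_l)$ bounded for every $i$. The elements $a_lg^l$ are distinct, so $d(o,q_l)\to\infty$. They centralise $C$, so each $q_l$ is minimal for $C$. If $i$ is good, then $h_i^+(q_l)+h_i^-(q_l)$ is the $\rho$-distance between $o$ and $q_l$ in $X_{z_i}$. By Lemma~\ref{lem:bounded}, the sequences $h_i^\pm(q_l)$ are thus bounded for good $i$.

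Suppose that $h_i^\pm(q_l)$ were bounded for all $i$ along a subsequence. Add to the $N$ standard pairs at level $m$ the pair $o,q_l$, with both weights equal to $\frac12d(o,q_l)$. As $m\to\infty$, the slack between $q_l$ and $z_i^{\pm m}o$ tends to $\frac12d(o,q_l)-h_i^\pm(q_l)$. The slack between $o$ and $z_i^{\pm m}o$ is $\frac12d(o,q_l)$. For $l$ large this contradicts Corollary~\ref{cor:gap}. Hence there is a bad index, say $N$, and $h_N^\pm(q_l)\to\infty$.

It suffices to show that $x_N$ vanishes on $C$. Otherwise choose $u\in C$ with $S=x_N(u)>K$. Write $q=q_l$, $h^\pm=h^\pm_N(q)$ and $L=m|z_N|$. Consider the two pairs
\begin{align*}
&w(q)=h^+/2, && w(z_N^mo)=L+h^+/2,\\
&w(uq)=h^+/2, && w(z_N^{-m}o)=L+h^-+S-h^+/2,
\end{align*}
together with the standard pairs of $z_1,\ldots,z_{N-1}$ at level $m$. Let $m\to\infty$. By \eqref{eq:equivariant}, the slacks between partners tend to $0$, and the other slacks behave as follows.
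\begin{itemize}
\item Between $q$ and $z_N^{-m}o$, and between $uq$ and $z_N^mo$, they tend to $S$.
\item Among $q$ and $uq$ they are at least $h^+-|u|$.
\item Between $z_N^mo$ and $z_N^{-m}o$ the slack is $h^-+S$.
\item Between $q$ or $uq$ and $z_i^{\pm m}o$, for $i<N$, their limits are at least $h^+/2-h_i^\pm(q)-|u|$.
\item All the remaining ones tend to infinity.
\end{itemize}
So for $l$ large the gaps tend to $S>K$. This contradicts Corollary~\ref{cor:gap}.
\end{proof}

\section{Artin groups}\label{sec:artin}

\subsection{Background on Euclidean Artin groups}

Let $n\in\{6,7,8\}$. We number the nodes of $E_n$ so that $1,3,4,5,\ldots,n$ is a path and the node $2$ is adjacent to $4$. The diagram $\widetilde E_n$ has an extra node $0$, adjacent to $2$, $1$ or $8$ for $n=6,7,8$, respectively. Let $A$ be its Artin group, and let $W$ be its Coxeter group, with generators $s_i$. Since the diagram is connected and simply laced, all the $T_i$ are conjugate in $A$.

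Let $\alpha_1,\ldots,\alpha_n$ be the simple roots of $E_n$, regarded as linear forms on the lattice $\Lambda$ spanned by the simple coroots $\alpha_1^\vee,\ldots,\alpha_n^\vee$. The translations of $W$ form a copy of $\Lambda$. We need the Bernstein relations, for which see \cite{vdL} or \cite[\S\S3.1--3.2]{Mac}.

\begin{thm}\label{thm:Bernstein}
There is a homomorphism $\lambda\mapsto Y^\lambda$ from $\Lambda$ to $A$ such that $Y^\lambda$ maps to the translation by $\lambda$ in $W$, and for $1\leq j\leq n$:
\begin{enumerate}
\item if $\alpha_j(\lambda)=0$, then $Y^\lambda$ commutes with $T_j$,
\item if $\alpha_j(\lambda)=1$, then $Y^\lambda=T_jY^{\lambda-\alpha_j^\vee}T_j$.
\end{enumerate}
\end{thm}

We identify $\Lambda$ with its image in $A$. If $l\in\{1,\ldots,n\}$ is adjacent to $j$, then $\alpha_j(-\alpha_l^\vee)=1$. Hence every homomorphism $\chi\colon\angled{\Lambda,T_j}\to\R$ satisfies
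\begin{equation}\label{eq:Bernstein}
\chi(\alpha_j^\vee)=2\chi(T_j).
\end{equation}

A \emph{tube} is a nonempty connected proper set of nodes of $\widetilde E_n$. Each tube $P$ is spherical, so it has a Garside element $\Delta_P$. The element $t_P=\Delta_P^2$ commutes with all $T_i$ for $i\in P$ \cite{BS}. Two tubes are \emph{compatible} if one contains the other, or if they are disjoint and no edge joins them. In that case the corresponding elements $t_P$ commute. Carr and Devadoss showed that the families of pairwise compatible tubes are the faces of an $n$-dimensional simplicial polytope \cite{CD}. In particular, each such family extends to one with $n$ tubes, which we call a \emph{maximal tubing}. Moreover, each tube in a maximal tubing can be replaced by a different tube so as to give another maximal tubing.

\begin{lem}\label{lem:independent}
The elements $t_P$ lie in the kernel of $A\to W$, and they are linearly independent in the abelianisation of this kernel.
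\end{lem}

\begin{proof}
Let $\mathcal R$ be the set of reflections of $W$. Following Tits \cite{Tits}, consider the homomorphism $A\to\Z[\mathcal R]\rtimes W$ sending $T_i$ to $(s_i,s_i)$. It maps $t_P$ to twice the sum of the reflections in $\angled{s_i\mid i\in P}$. Since $P$ is connected, the sum of its simple roots is a root. The corresponding reflection appears in the image of $t_Q$ only if $Q\supseteq P$. Thus the images are linearly independent.
\end{proof}

\subsection{Three kinds of flats}\label{sec:three}

Let $G$ be a group containing $A\times Z$, where $Z\cong\Z^k$. Set $N=n+k$ and $Z_\R=Z\otimes\R$. We consider the following subgroups, and linear forms on their real spans. All the forms vanish on $Z_\R$.
\begin{enumerate}[(a)]
\item The group $H=\Lambda\times Z$, with span $V$ and forms $\alpha_1,\ldots,\alpha_n$. We write $C_j=H\cap\ker\alpha_j$.
\item For $1\leq j\leq n$, the group $H_j=\angled{C_j,T_j}$, with span $V_j$. The forms are a form $\psi_j$ whose kernel is spanned by $C_j$, and the $\alpha_l$ with $l\neq j$, restricted to $C_j$ and extended by zero on $T_j$.
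\item For a maximal tubing $\N$, the group $H_\N=\angled{t_P\mid P\in\N}\times Z$, with span $V_\N$. The forms are the $\varphi_P$, for $P\in\N$, where $\varphi_P(t_Q)$ is $1$ if $Q=P$ and $0$ otherwise.
\end{enumerate}

\begin{lem}\label{lem:flats}
Each of these groups is free abelian of rank $N$, and each of the listed forms is branching.
\end{lem}

\begin{proof}
Recall that $\Lambda$ embeds in $W$, whereas the $t_P$, including $t_{\{j\}}=T_j^2$, map trivially to $W$. Together with Theorem~\ref{thm:Bernstein}(1) and Lemma~\ref{lem:independent}, this gives the first assertion.

(a) The element $T_j$ centralises $C_j$. An element of $H\cap A$ with trivial image in $W$ is trivial, so no nontrivial power of $T_j$ lies in $H$.

(b) The group $C_j$ is centralised by $\alpha_j^\vee\in\Lambda$. By considering images in $W$, no nontrivial power of this element lies in $H_j$. So $\psi_j$ is branching. The kernel of $\alpha_l$ is spanned by $\angled{C_j\cap C_l,T_j}$. This group is centralised by $t_P$, where $P=\{j,l\}$ if $j$ and $l$ are adjacent, and $P=\{l\}$ otherwise. The elements of $H_j\cap A$ with trivial image in $W$ are powers of $t_{\{j\}}$. So by Lemma~\ref{lem:independent} no nontrivial power of $t_P$ lies in $H_j$.

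(c) Replace $P$ by another tube $P'$ to obtain a maximal tubing. Then $t_{P'}$ commutes with $Z$ and with all $t_Q$ for $Q\in\N\setminus\{P\}$. By Lemma~\ref{lem:independent} it has no nontrivial power in $H_\N$.
\end{proof}

\subsection{Support lemma}

The next lemma fails for the diagrams $A_n$ and $D_n$, as their usual coordinates show.

\begin{lem}\label{lem:support}
Let $V$ be an $\ell^\infty$-space with coordinates $x_i$. Let $\alpha_1,\ldots,\alpha_n$ be linearly independent elementary forms with supports $e_1,\ldots,e_n$. Then there are no vectors $\beta_1,\ldots,\beta_n\in V$ such that
\begin{itemize}
\item the numbers $\alpha_l(\beta_j)$ form the Cartan matrix of $E_n$, and
\item $x_i(\beta_j)=0$ whenever $i\notin e_j$.
\end{itemize}
\end{lem}

\begin{proof}
Suppose that there are such vectors. Only the indices in $e_j\cap e_l$ contribute to $\alpha_l(\beta_j)$. So for distinct nodes $j,l$ we have:
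\begin{enumerate}[(i)]
\item if $j$ and $l$ are adjacent, then $x_i(\beta_j)\neq0$ for some $i\in e_j\cap e_l$,
\item if $j$ and $l$ are not adjacent and $e_j\cap e_l=\{i\}$, then $x_i(\beta_j)=0$.
\end{enumerate}
By (i), each of $e_2,e_3,e_5$ meets $e_4$, which has at most two elements. Hence there are distinct $j,l\in\{2,3,5\}$ and an index $i\in e_j\cap e_l\cap e_4$.

Suppose that $e_j\cap e_l=\{i\}$. Then $x_i(\beta_j)=x_i(\beta_l)=0$ by (ii). By (i), both $e_j$ and $e_l$ contain an element of $e_4$ other than $i$. There is at most one such element, so it lies in $e_j\cap e_l$, which is a contradiction. Thus $e_j=e_l$, and this set has two elements.

One of $j,l$, say $j$, is different from $2$, and so has a neighbour $p\neq4$. The node $p$ is not adjacent to $l$. By (i) there is $i'\in e_p\cap e_j=e_p\cap e_l$ with $x_{i'}(\beta_p)\neq 0$. By (ii), the set $e_p\cap e_l$ then has two elements. So $\alpha_j,\alpha_l,\alpha_p$ lie in the span of two coordinates, contrary to their independence.
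\end{proof}

\section{The main theorem}\label{sec:main}

Let $G$ be as in Theorem~\ref{thm:general}, and suppose that it acts geometrically on an injective space. By Theorem~\ref{thm:flat} and Lemma~\ref{lem:flats}, the spaces $V$, $V_j$ and $V_\N$ from Section~\ref{sec:three} are $\ell^\infty$-spaces, and all the forms listed there are elementary. Conjugation by an element of $A$ preserves translation lengths and fixes $Z$ pointwise.

\subsection{Generators lie on axes}

Let $(a,b,c,d,e)$ be the nodes $(1,3,4,6,0)$ if $n=6$, and $(7,6,5,3,2)$ if $n=7,8$. Then $a,b,c$ is a path, and the tubes
\[\{a\},\quad\{c\},\quad\{a,b,c\},\quad\{d\},\quad\{e\}\]
are pairwise compatible. Extend them to a maximal tubing $\N$. We write $\varphi_a$ for $\varphi_{\{a\}}$, and similarly $\varphi_c$.

\begin{lem}\label{lem:axis}
There is $\zeta\in Z_\R$ such that $T_a-\zeta$ spans an axis of $V_\N$.
\end{lem}

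\begin{proof}
Conjugation by $\Delta_{\{a,b,c\}}$ exchanges $T_a$ and $T_c$. Every tube of $\N$ other than $\{a\}$ and $\{c\}$ either contains $\{a,b,c\}$, or is disjoint from it and not joined to it by an edge. So this conjugation fixes all the other $t_P$ with $P\in\N$. It thus induces an isometric reflection $r$ of $V_\N$ that exchanges $\varphi_a$ with $\varphi_c$ and fixes the other forms $\varphi_P$.

An isometry of an $\ell^\infty$-space permutes the coordinates up to sign. So after renumbering the coordinates and changing their signs, $r$ either negates $x_1$, or exchanges $x_1$ and $x_2$, and it fixes the remaining coordinates. The forms $\varphi_a$ and $\varphi_c$ are elementary and linearly independent. Writing $\sim$ for proportionality, we can therefore assume that one of the following holds.
\begin{enumerate}[(I)]
\item The reflection $r$ negates $x_1$, and $\varphi_a\sim x_1-y$, $\varphi_c\sim x_1+y$, where $y=\pm x_w$ for some $w>1$.
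\item The reflection $r$ exchanges $x_1$ and $x_2$, and $\varphi_a\sim x_1-y$, $\varphi_c\sim x_2-y$, where $y=0$ or $y=\pm x_w$ for some $w>2$.
\end{enumerate}

In case (II), each of the other forms $\varphi_P$ is $r$-invariant. So it is either proportional to $x_1+x_2$, or involves neither $x_1$ nor $x_2$. Suppose that the first option never occurs. Then the axis corresponding to $x_1$ lies in the kernel of every $\varphi_P$ with $P\neq\{a\}$, and not in the kernel of $\varphi_a$. Hence it is spanned by a vector $T_a-\zeta$ with $\zeta\in Z_\R$, as desired.

It remains to rule out case (I), and case (II) with $\varphi_Q\sim x_1+x_2$ for some $Q\in\N\setminus\{\{a\},\{c\}\}$. For $f\in\{c,d,e\}$ let
\[U_f=Z_\R\oplus\R T_a\oplus\R T_f.\]
This subspace is the intersection of the kernels of the $\varphi_P$ with $P\neq\{a\},\{f\}$. So it is elementary, and Lemma~\ref{lem:elementary} applies to it.

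On $U_c$ we have $\varphi_a\sim x_1-y$ and $\varphi_c\sim x_1+y$ in both cases, since in case (II) we have $x_2=-x_1$ there. These two forms are independent on $U_c$, and hence so are $x_1$ and $y$. Thus $x_1$ and $y$ restrict, up to sign, to distinct coordinates of $U_c$, and $\varphi_a$ is not proportional to a coordinate of $U_c$.

Now choose $f\in\{d,e\}$, with $\{f\}\neq Q$ in case (II). On $U_f$ the form $\varphi_c$ vanishes, and in case (II) so does $\varphi_Q$. In both cases this gives $y=-x_1$ on $U_f$. Thus $\varphi_a$ is proportional to a coordinate of $U_f$.

However, $c$ and $f$ are the ends of a path of three nodes, none of which is equal or adjacent to $a$. So some element of $A$ commutes with $T_a$ and conjugates $T_c$ to $T_f$. It induces an isometry $U_c\to U_f$ that preserves $\varphi_a$. This is a contradiction.
\end{proof}

\begin{lem}\label{lem:axis j}
For each $1\leq j\leq n$, the vector $v_j=T_j-\zeta$ spans an axis of $V_j$.
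\end{lem}

\begin{proof}
Conjugate $H_\N$ by an element of $A$ taking $T_a$ to $T_j$, and let $V'$ be the span of the resulting subgroup. By Lemma~\ref{lem:axis}, exactly one coordinate $x$ of $V'$ is nonzero on $v_j$. Choose its sign so that $x(v_j)>0$.

The space $U=Z_\R\oplus\R T_j$ lies in both $V'$ and $V_j$, and inherits the same norm from them. It is elementary in $V'$, and also in $V_j$, where it is cut out by the $\alpha_l$ with $l\neq j$. By Lemma~\ref{lem:elementary} applied in $V'$, the restriction of $x$ is the only coordinate of $U$ that is nonzero on $v_j$. By the same lemma applied in $V_j$, every coordinate of $V_j$ that is nonzero on $v_j$ agrees with $\pm x$ on $U$.

Choose $z\in\angled{T_j^2}\times Z$ so close in direction to $v_j$ that $x$ dominates at $z$ in $V'$. By Theorem~\ref{thm:flat}(2), the norm of $V_j$ is differentiable at $z$. So only one coordinate of $V_j$ takes the value $\pm|z|=\pm x(z)$ at $z$. Hence only one coordinate of $V_j$ is nonzero on $v_j$.
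\end{proof}

\subsection{The translation lattice}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Let $x_1,\ldots,x_N$ be the coordinates of $V$, and let $e_j$ be the support of the elementary form $\alpha_j$. Set
\[\beta_j=\alpha_j^\vee-2\zeta\in V.\]
The roots vanish on $Z_\R$, so the numbers $\alpha_l(\beta_j)$ form the Cartan matrix of $E_n$. To contradict Lemma~\ref{lem:support}, it suffices to show that $x_i(\beta_j)=0$ for $i\notin e_j$.

For such $i$, the axis corresponding to $x_i$ lies in $\ker\alpha_j$. Hence $x_i$ dominates at some $z\in C_j$. The centraliser of $z$ contains $H$ and $T_j$. By Theorem~\ref{thm:flat}(2), the coordinate $x_i$ extends to a homomorphism $\chi$ on this centraliser, and $\chi$ is the derivative of the norm of $V_j$ at $z$. So on $V_j$ the form $\chi$ is a coordinate, for a suitable choice of sign, and it dominates at $z$.

By Lemma~\ref{lem:axis j}, exactly one coordinate $y$ of $V_j$ is nonzero on $v_j$. The form $\psi_j$ is elementary and $\psi_j(v_j)\neq0$. So $\psi_j$ is proportional to $y$, or to $y\pm y'$ for another coordinate $y'$. Since $\psi_j(z)=0$, neither $y$ nor $-y$ dominates at $z$. Therefore $\chi\neq\pm y$, and consequently $\chi(v_j)=0$. In other words, $\chi(T_j)=x_i(\zeta)$. By \eqref{eq:Bernstein},
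\[x_i(\alpha_j^\vee)=2\chi(T_j)=2x_i(\zeta).\]
Thus $x_i(\beta_j)=0$, as required.
\end{proof}

\end{document}
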